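\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Dd}{\mathcal{D}}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theo]{Definition}

\title{A short construction of regular graphs\\ of large girth in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each $d\ge 2$ we give two explicit infinite families of connected
$(d+1)$-regular graphs, one bipartite and one not, whose members $G$ have girth
at least $\frac43\log_d|G|$. This contains a theorem of Dahan, where $d\ge10$
and the constant lies between $1.06$ and $\frac43$ (half of that in the
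non-bipartite case). The proof is self-contained and uses only $3\times3$
matrices. It needs no quaternion arithmetic, no classification of subgroups,
no estimate on gaps between primes and no computer. When $d$ is a prime power
the construction reaches the constant $\frac32$, and this margin allows any
other $d$ to be rounded up crudely.
\end{abstract}

\section{Introduction}

Counting the vertices of a ball gives the Moore bound: for $d\ge2$, a
$(d+1)$-regular graph $G$ of order $|G|$ satisfies
\[
\girth(G)\le 2\log_d|G|+2 .
\]
To measure how close one can get, let $\gamma_{d+1}$ be the supremum of the
numbers $c$ such that infinitely many $(d+1)$-regular graphs have
$\girth(G)\ge c\log_d|G|$. Thus $\gamma_{d+1}\le2$, while Erd\H{o}s and
Sachs~\cite{ErSa63} showed that $\gamma_{d+1}\ge1$. Explicit constructions give
the following.
\begin{enumerate}
\item $\gamma_{d+1}\ge\frac43$ when $d$ is an odd prime, by Lubotzky, Phillips
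and Sarnak~\cite{LPS88} and Margulis~\cite{Ma88}, and when $d$ is a power of an
odd prime, by Morgenstern~\cite{Mo94}.
\item $\gamma_{d+1}\ge\frac43\log_q d$ for any odd prime power $q>d$, from
regular subgraphs of the components of the graphs $D(k,q)$. This is due to
Lazebnik, Ustimenko and Woldar~\cite{LUW95,LUW97}. Taranchuk~\cite{Ta22} gave a
short proof of the girth bound for $D(k,q)$.
\item For $d\ge10$ not a prime power, Dahan~\cite[Theorem~1.1]{Da14} gives
explicit infinite families of connected $(d+1)$-regular graphs, $G_n$ bipartite
and $H_n$ non-bipartite, with
\[
\girth(G_n)\ge c(d)\log_d|G_n|-\log_d4,\qquad
\girth(H_n)\ge \tfrac12c(d)\log_d|H_n| .
\]
Here $c(d)\le\frac43$. The lower bounds he tabulates for $c(d)$ run from
$1.061$, at $d=20$, up to $1.33$, for odd $d\ge1335$ and even $d\ge4826$.
\item $\gamma_{d+1}\ge\frac85$ when $d$ is the cube of a prime power, by a 2026
construction credited to Double Agent in~\cite[Lemma~5]{KaRo26}.
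\end{enumerate}
Our aim is a simple proof of the third result. The original one uses unique
factorization of integral quaternions, the theorems on sums of three and four
squares, the subgroup structure of $PSL_2$, two explicit estimates on the
distribution of primes, and a computer. We replace all of this by linear
algebra, and obtain a stronger statement.

\begin{Theo}\label{th:main}
For every integer $d\ge2$ there are explicit infinite families $\{G_n\}_n$ and
$\{H_n\}_n$ of connected $(d+1)$-regular graphs, with $G_n$ bipartite and $H_n$
non-bipartite, such that
\[
\girth(G_n)\ge\tfrac43\log_d|G_n|
\qquad\text{and}\qquad
\girth(H_n)\ge\tfrac43\log_d|H_n| .
\]
\end{Theo}

In particular Dahan's theorem holds with $c(d)=\frac43$ for all $d$, which
covers every entry of his table.

\paragraph{The main inequality}
Let $d\ge2$ and $m\ge2$ be integers and let $q\ge d$ be a prime power.
Section~\ref{sec:proof} constructs two connected $(d+1)$-regular graphs, a
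bipartite one $G_{d,q,m}$ and a non-bipartite one $H_{d,q,m}$. If $X$ is either
of them, then
\begin{equation}\label{eq:main}
|X|\le 4q^{8m+1}\qquad\text{and}\qquad \girth(X)\ge 12m-2 .
\end{equation}
We call this the \textbf{main inequality}. It gives
$\girth(X)\ge\frac32\log_q|X|-7$.

\paragraph{The main inequality implies Theorem~\ref{th:main}}
Since $\frac32=\frac98\cdot\frac43$, a rough choice of $q$ is enough.

\begin{Lem}\label{lem:q}
For every integer $d\ge2$ there is a prime power $q\ge d$ with $(q/d)^8<d$.
\end{Lem}

\begin{proof}
If $d>256$, take the power of $2$ with $d\le q<2d$. If $10\le d\le256$, take the
first $q\ge d$ among
\[
13,\ 17,\ 23,\ 32,\ 43,\ 53,\ 71,\ 89,\ 113,\ 151,\ 199,\ 256 .
\]
Then $q/d\le\frac43$, and $(\frac43)^8=\frac{65536}{6561}<10$. If $d\le9$, take
$q=d$, except that $q=7$ for $d=6$.
\end{proof}

Fix such a $q$. As $d^9>q^8$, we have $(d^9/q^8)^m\ge4qd^2$ for all large $m$.
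For these $m$, \eqref{eq:main} gives $|X|\le d^{9m-2}$, so that
\[
\tfrac43\log_d|X|\le 12m-\tfrac83<\girth(X).
\]
The orders tend to infinity because the girths do. Hence the graphs $G_{d,q,m}$
and $H_{d,q,m}$, for these $m$, form the families of Theorem~\ref{th:main}.

\section{Proof of the main inequality}\label{sec:proof}

A short cycle will produce a nonzero rational function with few poles and with
zeros of high order at both $0$ and $\infty$. Comparing zeros and poles then
bounds the length of the cycle.

\subsection{The generators and their products}

\paragraph{Matrices}
Let $F=\F_q$ and $K=\F_{q^3}$. After choosing a basis of $K$ over $F$, we regard
$F$-linear maps of $K$ as $3\times3$ matrices. An element $a\in K$ is identified
with multiplication by $a$, so that
\[
\tr a=a+a^q+a^{q^2},\qquad \det a=a^{1+q+q^2}.
\]
The bilinear form $(u,v)\mapsto\tr(uv)$ on $K$ is nondegenerate. The Frobenius
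map $\sigma\colon u\mapsto u^q$ preserves this form and permutes a normal basis
cyclically. Let $z$ be an indeterminate and put $\tau=z\sigma$. Then
\[
\tau a=a^q\tau\quad(a\in K),\qquad \tau^3=z^3,\qquad \det(1-\tau)=1-z^3 .
\]
Consequently the series $\sum_{j\ge0}a_j\tau^j$ with $a_j\in K$ form a ring
$\Rr$ of $3\times3$ matrices over $F[[z]]$. In such a series the coefficient
$a_j\sigma^j$ of $z^j$ is \emph{either zero or invertible}.

For a matrix $M$ over $F(z)$, define $M^*$ by taking the adjoint of $M$ for the
above form and replacing $z$ by $1/z$. We have
\[
(MN)^*=N^*M^*,\qquad a^*=a,\qquad \tau^*=\tau^{-1},\qquad
(\tr M^*)(z)=(\tr M)(1/z).
\]

\paragraph{Generators}
The plane $\{u\in K:\tr u=0\}$ contains $q+1$ lines through $0$. Squaring
permutes the group $K^\times/F^\times$, whose order $q^2+q+1$ is odd. So we can
fix a set $\Dd\subset K^\times$ of $d+1$ elements such that
\[
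\tr(x^2)=0\quad\text{for all }x\in\Dd,
\]
and such that no two of them, and no two of their squares, are proportional over
$F$. For $x\in\Dd$, put
\[
s_x=x^{q+1}(1-\tau)x^{-2}=x^{q-1}-x^{1-q}\tau,\qquad
r_x=x^2(1+\tau+\tau^2)x^{-q-1}.
\]
Since $s_xr_x=1-z^3$ and $(\det x)^{q+1}=(\det x)^2$, we get
\begin{equation}\label{eq:inverse}
s_x^{-1}=\frac{r_x}{1-z^3}\in\Rr,\qquad \det s_x=1-z^3 .
\end{equation}

\begin{Def}
A \emph{reduced product of length $2k$}, where $k\ge1$, is a matrix
\[
w=s_{x_1}s_{x_2}^{-1}\cdots s_{x_{2k-1}}s_{x_{2k}}^{-1},
\]
with $x_i\in\Dd$ and $x_i\ne x_{i+1}$ for all $i$ modulo $2k$.
\end{Def}

By~\eqref{eq:inverse}, such a $w$ lies in $\Rr$ and has determinant $1$, and
both $(1-z^3)^kw$ and $(1-z^3)^kw^{-1}$ have polynomial entries. We need two
more properties.

\begin{Lem}\label{lem:unitary}
Every reduced product satisfies $w^*=w^{-1}$.
\end{Lem}

\begin{proof}
Let $x\in\Dd$ and $b=x^{q-1}$. Then
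\[
s_x^*s_x=(b-\tau^{-1}b^{-1})(b-b^{-1}\tau)=b^2+b^{-2q^2}-\tau-\tau^{-1},
\]
and $b^2+b^{-2q^2}=(x^{2q}+x^{2q^2})/x^2=-1$ because $\tr(x^2)=0$. So $s_x^*s_x$
does not depend on $x$. Hence each matrix $M=s_xs_y^{-1}$ satisfies $M^*M=1$,
and this property passes to products.
\end{proof}

\begin{Lem}\label{lem:free}
No reduced product is equal to $1$.
\end{Lem}

\begin{proof}
Let $S_x$ and $R_x$ be the values of $s_x$ and $r_x$ at $z=1$. They are the maps
\[
S_x(u)=x^{q-1}u-x^{1-q}u^q,\qquad R_x(u)=x^2\tr(x^{-q-1}u).
\]
For distinct $x,y\in\Dd$ we therefore have
\begin{equation}\label{eq:pingpong}
S_x(y^2)=\delta\,x^{-q-1},\qquad R_x(y^{-q-1})=\varepsilon\,x^2,
\end{equation}
where $\delta=x^{2q}y^2-x^2y^{2q}$ and $\varepsilon=\tr\big((xy)^{-q-1}\big)$.
We check that $\delta$ and $\varepsilon$ lie in $F^\times$.

First, $\delta^q-\delta=y^{2q}\tr(x^2)-x^{2q}\tr(y^2)=0$, so $\delta\in F$, and
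$\delta\neq0$ because $y^2/x^2\notin F$. Next, $u^{-q-1}=u^{q^2}/\det u$ for
$u\in K^\times$, so $\varepsilon=\tr(xy)/\det(xy)$. If $\tr(xy)$ were $0$, the
trace form would vanish identically on the plane $Fx+Fy$. This is impossible,
since the orthogonal complement of a plane in $K$ is a line.

Now the value of $(1-z^3)^kw$ at $z=1$ is
$S_{x_1}R_{x_2}\cdots S_{x_{2k-1}}R_{x_{2k}}$. Applying~\eqref{eq:pingpong} from
right to left, we see that this map sends $x_1^{-q-1}$ to a nonzero multiple of
itself. If $w$ were $1$, the map would be zero.
\end{proof}

\subsection{Definition of the graphs $G_{d,q,m}$}

Let $\Rr_m$ be the reduction of $\Rr$ modulo $z^{3m}$. It consists of the
$q^{9m}$ matrices $\sum_{j<3m}a_j\tau^j$ over $F[z]/(z^{3m})$. Put
\[
A=\{g\in\Rr_m:\det g=1\},\qquad B=\{g\in\Rr_m:\det g=1-z^3\}.
\]
These sets are disjoint, as $m\ge2$. By~\eqref{eq:inverse}, each map
$g\mapsto gs_x$ is a bijection from $A$ to $B$.

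\begin{Def}
Join each $g\in A$ to $gs_x\in B$, for every $x\in\Dd$. The graph $G_{d,q,m}$ is
the connected component of $1$ in the resulting bipartite graph.
\end{Def}

The $s_x$ are distinct in $\Rr_m$, because their constant terms $x^{q-1}$ are
distinct. So $G_{d,q,m}$ is a simple, connected, bipartite, $(d+1)$-regular
graph.

\begin{Lem}\label{lem:order}
$|G_{d,q,m}|\le 2q^{8m+1}$.
\end{Lem}

\begin{proof}
Choose the coefficients $a_0,a_1,\dots,a_{3m-1}$ of an element $g\in A$ one
after the other; necessarily $a_0\ne0$. Let $j$ be one of the $m-1$ indices
$3,6,\dots,3m-3$, so that $\tau^j=z^j$. The coefficient of $z^j$ in $\det g$ is
$\det(a_0)\tr(a_0^{-1}a_j)$ plus a function of $a_0,\dots,a_{j-1}$. It must
vanish, which leaves $q^2$ values of $a_j$ instead of $q^3$. Hence
$|B|=|A|\le q^{9m-(m-1)}$.
\end{proof}

\subsection{Girth and final proof}

\begin{Prop}\label{prop:girth}
$\girth(G_{d,q,m})\ge12m$.
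\end{Prop}

\begin{proof}
A cycle of length $2k$, read from a vertex $g\in A$, visits
$g,\ gs_{x_1},\ gs_{x_1}s_{x_2}^{-1},\dots$, and $x_i\ne x_{i+1}$ because
consecutive edges are distinct. It thus gives a reduced product $w$ of length
$2k$ with $w\equiv1\pmod{z^{3m}}$. Consider the rational function
\[
f(z)=\det(1-w).
\]
By Lemma~\ref{lem:free}, $1-w$ is a nonzero element of $\Rr$. Its lowest term is
$a\sigma^jz^j$ with $j\ge3m$ and $a\sigma^j$ invertible. Hence $f\ne0$, and $f$
has a zero of order $3j\ge9m$ at $0$.

The eigenvalues $\lambda_1,\lambda_2,\lambda_3$ of $w$ have product $1$, so
expanding $\prod_i(1-\lambda_i)$ gives
\[
f=\tr(w^{-1})-\tr(w).
\]
This shows that $P=(1-z^3)^kf$ is a polynomial. With Lemma~\ref{lem:unitary} it
also shows that $f(1/z)=-f(z)$. So $f$ has a zero of order at least $9m$ at
$\infty$ as well, that is, $\deg P\le3k-9m$. But $P$ is a nonzero multiple of
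$z^{9m}$. Therefore $9m\le3k-9m$, or $2k\ge12m$.
\end{proof}

This proves~\eqref{eq:main} for $G=G_{d,q,m}$. The non-bipartite graph is
obtained by switching two distant edges between two copies of $G$.

\begin{Prop}\label{prop:nonbip}
From $G$ one can construct a connected, non-bipartite, $(d+1)$-regular graph
$H_{d,q,m}$ of order $2|G|$ and girth at least $12m-2$.
\end{Prop}

\begin{proof}
Choose an edge $uu'$ on a cycle of $G$. The graph $G-uu'$ is connected. Since
$d+1\ge3$, it has at least as many edges as vertices, so it contains a cycle
$Z$. Let $v$ be a vertex of $Z$ whose distance $\rho$ from $u$ in $G$ is
maximal. As $G$ is bipartite, both neighbours of $v$ on $Z$ are at distance
$\rho-1$ from $u$. So two different paths of length $\rho$ join $u$ to $v$, and
$\rho\ge6m$ by Proposition~\ref{prop:girth}. Let $v'$ be one of these
neighbours, and let $G'=G-uu'-vv'$. This graph is still connected.

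Any two of $u,u',v,v'$ are at distance at least $6m-2$ in $G'$. For the pairs
$\{u,u'\}$ and $\{v,v'\}$ this follows from the girth of $G$, and for the other
pairs from $\rho\ge6m$.

Form $H_{d,q,m}$ from two copies of $G'$, marked by subscripts $1$ and $2$, by
adding the four disjoint edges
\[
u_1u'_2,\qquad u'_1u_2,\qquad v_1v_2,\qquad v'_1v'_2 .
\]
It is connected and $(d+1)$-regular. A path from $u_1$ to $v_1$ in the first
copy and a path from $v_2$ to $u'_2$ in the second have lengths of opposite
parity. With the edges $v_1v_2$ and $u'_2u_1$ they form an odd cycle. Finally, a
cycle inside one copy has length at least $12m$. Any other cycle uses at least
two new edges, and consecutive new edges on it are separated by paths of length
at least $6m-2$. Its length is thus at least $2(6m-2)+2=12m-2$.
\end{proof}

Together with Lemma~\ref{lem:order}, this proves~\eqref{eq:main} for
$H_{d,q,m}$ and completes the proof of Theorem~\ref{th:main}.

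\section*{Concluding remarks}

\paragraph{On earlier work}
Bounding the girth by playing a congruence against a size estimate is the method
of~\cite{LPS88,Ma88}, and of~\cite{Mo94} over function fields. Lowering the
degree by discarding generators is the idea of~\cite{Da14}, and has a
counterpart in~\cite{LUW97}. Up to scalars in $K$, the $s_x$ are elements
$1-a\tau$ of a cyclic division algebra, of the kind used by Cartwright and
Steger~\cite{CaSt98} and by Lubotzky, Samuels and Vishne~\cite{LSV05}.
Lemma~\ref{lem:unitary} places the reduced products in a unitary group of that
algebra. Unitary groups of division algebras of degree three were used by
Ballantine and Ciubotaru~\cite{BaCi11} to build biregular Ramanujan graphs.
Lemma~\ref{lem:free} is a ping-pong argument, and edge switching is a standard
device. No result of these papers is used in the proof.

We know the $\frac85$ construction only through its statement in~\cite{KaRo26},
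so we cannot say how much its method shares with ours. Where it applies, its
constant is better. It does not yield Dahan's theorem by deleting edges: for
$d=10$ this gives $\frac85\log_{27}10<1.12$, whereas $c(10)\ge1.28$ is required.

\paragraph{Why a margin above $\frac43$ helps}
A construction with constant $\frac43$ at prime powers, such as those of items 1
and 2 in the introduction, gives only $\frac43\log_qd$ after rounding $d$ up to
$q$. To reach $1.33$ one then needs $q\le d^{400/399}$, which is why explicit
prime estimates and a numerical search enter. Even these do not quite suffice.
The least prime power above $1335$ is $1361$, and
$\frac43\log_{1361}1335=1.3297\ldots$, just below the value stated for $d=1335$
in the arXiv version of~\cite{Da14}. Theorem~\ref{th:main} shows that the stated
value is nevertheless correct.

\paragraph{Symmetry and expansion}
The graphs of~\cite{Da14} are Cayley graphs of $PGL_2$ or $PSL_2$ over a prime
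field, and the non-bipartite ones are observed there to be expanders. Neither
property is part of the theorem reproved here, and we claim neither for our
graphs.

\end{document}
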